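\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\PP{\mathbb{P}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cW{\mathcal{W}}
\def\m{\mathfrak{m}}
\def\fU{\mathfrak{U}}
\def\Spec{\operatorname{Spec}}
\def\Sing{\operatorname{Sing}}
\def\Reg{\operatorname{Reg}}
\def\ini{\operatorname{in}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\title{Functorial Resolution of Singularities of Arithmetical Threefolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that reduced quasi-excellent Noetherian schemes of dimension at most three have a resolution of singularities which commutes with all regular morphisms. The characteristic and the residue fields are arbitrary. The resolution is the blowing up of an ideal whose zero locus is the singular locus. It is equivariant for all automorphisms, and it extends to algebraic spaces and Deligne--Mumford stacks. In any dimension, the same construction resolves singularities above all points of codimension at most three.
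\end{abstract}

\tableofcontents

\section{Introduction.}

Many applications of Resolution of Singularities need a resolution which respects group actions and can be glued from local pieces. In characteristic zero, Hironaka's theorem \cite{Hi} was made canonical for varieties in \cite{Vi}\cite{BM}. M. Temkin \cite{Te2} then obtained functoriality for all regular morphisms of quasi-excellent schemes. In arbitrary characteristic, V. Cossart, U. Jannsen and S. Saito \cite{CJS} constructed a canonical resolution of excellent surfaces.

In dimension three, V. Cossart and O. Piltant proved that every reduced, separated, quasi-excellent Noetherian scheme has a good resolution which is locally projective (\cite{CP} Theorem 1.1). Their construction depends on choices of finite projections, of local uniformizations and of a way to patch them. Projective versions, due to Temkin and to J. Koll\'ar and J. Witaszek, are discussed in \cite{KW}. It is pointed out there that equivariance is unknown, and that this obstructs the passage to stacks. Functorial resolution in positive and mixed characteristic appears as a hypothesis in \cite{AT}. Our main result establishes it for threefolds.

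\begin{thm}\label{main}
Consider pairs $(\X,Z)$, where $\X$ is a reduced quasi-excellent Noetherian scheme of dimension at most three and $Z\supseteq\Sing\X$ is a nowhere dense closed subset. One can attach to each pair a morphism $\pi:\X'\to\X$ in such a way that:
\begin{itemize}
\item[(i)] $\X'$ is regular;
\item[(ii)] $\pi$ is the blowing up of an ideal with zero locus $Z$; in particular it is projective, and an isomorphism above $\X\setminus Z$;
\item[(iii)] $\pi^{-1}(Z)$ is a strict normal crossings divisor;
\item[(iv)] if $(\Y,f^{-1}(Z))$ is another such pair and $f:\Y\to\X$ is a regular morphism, then $\Y'=\X'\times_\X\Y$.
\end{itemize}
\end{thm}

The main case is $Z=\Sing\X$. Property (iv) covers automorphisms, \'etale morphisms, localizations, completions and separable extensions of a ground field. The scheme $\X$ need not be separated.

\begin{cor}\label{corlocal}
A reduced complete Noetherian local ring $A$ of dimension three has an ideal $I$, invariant under all ring automorphisms of $A$, such that $V(I)=\Sing(\Spec A)$ and the blowing up of $I$ is regular.
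\end{cor}

\begin{cor}\label{cormodel}
Let $\cO$ be an excellent Dedekind domain with quotient field $F$, and let a finite group $G$ act on a regular projective surface $\Sigma/F$. Then $\Sigma$ has a regular, flat and projective model over $\cO$ to which the action extends.
\end{cor}

\begin{cor}\label{corstack}
Properties (i)(ii)(iii) of Theorem \ref{main} can be achieved for reduced quasi-excellent Noetherian algebraic spaces and Deligne--Mumford stacks of dimension at most three. More generally, they can be achieved for every reduced Noetherian algebraic stack with a quasi-excellent smooth atlas $U$ such that each point of the stack lifts to a point of codimension at most three in $U$.
\end{cor}

\begin{rem}
We do not prove that $\pi$ is a composition of blowing ups along regular centers. The problem of Hironaka Resolution for threefolds, raised in \cite{CP} Remark 1.4, is not settled here. Our proof uses the theorem of Cossart and Piltant, and it does not provide an algorithm.
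\end{rem}

For varieties in positive characteristic, several results have been announced recently. The report \cite{JS} sketches resolution over perfect fields of large characteristic, and mentions an anonymous formalized proof in all positive characteristics. The preprint \cite{Ti} claims a canonical resolution over perfect fields, and \cite{MN} deals with torus actions. None of these is used below.

We prove Theorem \ref{main} in a form which makes sense in every dimension. The codimension of a point is the dimension of its local ring.

\begin{thm}\label{codimthree}
To every pair $(\X,Z)$ as above, with $\X$ of arbitrary dimension, one can attach a finite sequence of blowing ups $\pi:\X'\to\X$ with the following properties. The first center is $Z$ and all centers lie above $Z$. The centers commute with all regular morphisms of pairs. Above each point of codimension at most three in $\X$, the scheme $\X'$ is regular and $\pi^{-1}(Z)$ is a strict normal crossings divisor.
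\end{thm}

The main step is the following local statement. No finiteness or continuity assumption is made on the group.

\begin{thm}\label{local}
Let $(A,\m,k)$ be a reduced complete Noetherian local ring with $1\le\dim A\le3$, and let $H$ be any group of automorphisms of $A$. Let $\X\to\Spec A$ be the blowing up of an invariant ideal with nowhere dense zero locus, and let $D_1,D_2\subset\X$ be invariant reduced closed subschemes. Assume that, away from the closed fiber, $\X$ is regular and $D_1,D_2$ are regular divisors, possibly empty, which meet transversally.

Then some $H$-invariant ideal of $\cO_\X$ containing a power of $\m$ has a regular blowing up, on which the closed fiber and the preimage of $D_1\cup D_2$ together form a strict normal crossings divisor.
\end{thm}

\subsection{Overview of the content and proof of Theorem \ref{main}.}

Chapter 2 gives equivariant versions of principalization and of Zariski's patching. Chapter 3 studies the projective limit of all equivariant models. It reduces Theorem \ref{local} to finding, along certain real semivaluations $v$, a regular local ring which is stable under a subgroup of finite index (Theorem \ref{stable}). When $v$ has rational rank two or three, this follows from the factorization theorem for surfaces (chapter 4).

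Chapter 5 treats rational rank one and contains the main idea. We replace regular local rings by a larger class of objects, called cells. These are discrete valuations $w\le v$ with a regular graded ring, and one may think of them as two-dimensional polydiscs around $v$. We show that the translates of a suitable cell have a least upper bound, and that this upper bound is again a cell. The geometric reason is that a certain fiber of a birational morphism of regular threefolds is a regular curve (Proposition \ref{fiber}).

Chapter 6 deduces functoriality by applying Theorem \ref{local} to complete local rings with very many automorphisms. The passage from local to global follows Temkin's induction on codimension \cite{Te1}\cite{Te2}.

\section{Equivariant models.}

\subsection{Known results and notations.}

We use the following three results. They are \cite{CP} Theorem 1.1 and Proposition 4.4; \cite{CJS} Theorems 0.1 and 0.3, with the paragraph following the latter; and \cite{Ab} Theorem 3. We write s.n.c. for strict normal crossings.

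\begin{prop}\label{CP}\textbf{(Cossart-Piltant).}
Let $\Y$ be a reduced separated excellent scheme of dimension at most three.
\begin{itemize}
\item[(i)] There is a proper birational morphism $\Y'\to\Y$ with $\Y'$ regular which is an isomorphism above $\Reg\Y$.
\item[(ii)] If $\Y$ is regular, any ideal with nowhere dense zero locus becomes invertible after blowing ups along regular centers lying above this locus.
\end{itemize}
\end{prop}

\begin{prop}\label{CJS}\textbf{(Cossart-Jannsen-Saito).}
Let $D$ be a reduced excellent scheme of dimension at most two.
\begin{itemize}
\item[(i)] $D$ is resolved by a sequence of blowing ups along regular centers contained in the successive singular loci. The sequence is compatible with the automorphisms of $D$.
\item[(ii)] Assume that $D$ is closed in a regular excellent scheme $\Y$, and let $E$ be an s.n.c. divisor containing no component of $D$. Call boundary the union of the preimage of $E$ and of the exceptional divisors. There is a sequence of blowing ups which makes the strict transform of $D$ regular and transverse to the boundary. Its centers are regular, lie in the strict transforms of $D$, lie above $\Sing D\cup(D\cap E)$, and have normal crossings with the boundary. The sequence is compatible with the automorphisms of $(\Y,D,E)$.
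\end{itemize}
\end{prop}

\begin{prop}\label{Abh}\textbf{(Zariski, Abhyankar).}
If $R\subseteq R'$ are two-dimensional regular local rings with the same quotient field and $R'$ dominates $R$, then $R'$ is an iterated quadratic transform of $R$.
\end{prop}

{\it Up to the end of chapter 5, $A$, $H$ and $\X$ are as in Theorem \ref{local}.}

\begin{defn}\textbf{(Models).}
An ideal is open if it contains a power of $\m$. A model is the blowing up of $\X$ along an open ideal. For a subgroup $G\subseteq H$, a $G$-model is the blowing up of $\X$ along a $G$-invariant open ideal.
\end{defn}

Let $\rho$ be the blowing up of an ideal $I$, and let $J$ be an ideal on its source. Blowing up $I$ and then $J$ is the same as blowing up $I\cdot\rho_*(I^nJ)$ for $n\gg0$ (\cite{St} Tag 080B). Hence the blowing up of a $G$-model along an invariant open ideal is a $G$-model. Moreover, every $G$-model has a $G$-linearized ample invertible sheaf.

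We first blow up $\m$ and the product of the ideals of pairwise intersections of irreducible components of $\X$. We may thus assume that $\m\cO_\X$ is invertible and that every model is a disjoint union of integral schemes.

\begin{lem}\label{regmodels}
Every model is dominated by a regular model whose closed fiber has s.n.c. support.
\end{lem}

\begin{proof}
Let $\Y'\to\Y$ be given by Proposition \ref{CP}(i). It is dominated by the blowing up $\Y_1$ of $\Y$ along an open ideal $J$ (\cite{St} Tag 081T). Let $\Y''\to\Y'$ make $J$ invertible as in Proposition \ref{CP}(ii). This morphism is the blowing up of an open ideal $Q$, and it factors through $\Y_1$. So $\Y''$ is the blowing up of $Q\cO_{\Y_1}$, hence a model. Now apply Proposition \ref{CJS}(ii) to its reduced closed fiber.
\end{proof}

\subsection{Principalization.}

We need an equivariant form of Proposition \ref{CP}(ii). We obtain it by resolving the generic member of a linear system. See \cite{CPS} for recent work deducing principalization from desingularization.

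\begin{prop}\label{princ}
Let $\Y$ be a $G$-model and $J$ a $G$-invariant open ideal on $\Y$. There is a $G$-model $\Y'\to\Y$ on which $J$ is invertible, with the following property. Above $\Reg\Y$, it is a composition of blowing ups along regular centers, each contained in the locus where the pullback of $J$ is not invertible.
\end{prop}

\begin{proof}
Choose a linearized invertible sheaf $L$ such that $J^2L$ is globally generated. Let $f_1,\dots,f_n$ be minimal generators of the $A$-module $\Gamma(\Y,J^2L)$. Put $A'=A[t_1,\dots,t_n]_{\m A[t]}$ and $f=\sum t_lf_l$. Each $g\in G$ transforms $(f_l)$ by a matrix in $\mathrm{GL}_n(A)$. So $g$ extends to an automorphism of $A'$ which fixes $f$.

Let $U$ be a regular modification of $U_0:=\Reg\Y$ and $U'=U\otimes_AA'$. Denote by $J_U$ the ideal $J\cO_U$ divided by its divisorial part. Let $S_U\subset U'$ be the divisor with local equation $\sum t_lf'_l$, where the $f'_l$ are the generators of $J_U^2$ induced by the $f_l$. For $y\in U$, let $y^\natural$ be the generic point of the fiber of $U'\to U$ at $y$. Then:
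\begin{itemize}
\item $S_U$ is regular away from the preimage of $V(J_U)$, and this preimage has codimension at least two;
\item $S_U$ has multiplicity $2\,\mathrm{ord}_yJ_U$ at $y^\natural$.
\end{itemize}
In particular $S_{U_0}$ is reduced, and it has dimension at most two. Apply Proposition \ref{CJS}(i) to it, and blow up $U'_0$ along the same centers $C'_0,C'_1,\dots$.

We construct a sequence $U_0\leftarrow U_1\leftarrow\cdots$ together with open sets $V_i\subseteq U'_i$ containing all points $y^\natural$, such that $V_i$ is also open in the $i$-th blowing up of $U'_0$. Suppose $U_i$ and $V_i$ are given. On $V_i$, the strict transform of $S_{U_0}$ is $S_{U_i}$. So $C'_i\cap V_i$ lies in $V(J_{U_i})_{\mathrm{red}}\otimes_kk(t)$, which has dimension at most one. Each component of $C'_i\cap V_i$ is therefore the closure of some $y^\natural$, or a closed point which is not of this form. We delete the latter points from $V_i$. What remains of $C'_i$ is the preimage of
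$$C_i:=\{y\in U_i:\ y^\natural\in C'_i\}\subseteq V(J_{U_i}),$$
and $C_i$ is regular by flat descent. Blowing up $C_i$ defines $U_{i+1}$ and $V_{i+1}$.

The $C'_i$ are stable under the extensions of the elements of $G$, so the $C_i$ are $G$-invariant. At the last step $S_{U_i}$ is regular at all points $y^\natural$, so $J_{U_i}$ is the unit ideal. The composition $U_i\to U_0$ is the blowing up of an invariant open ideal. Extend it to $\Y$ by schematic closure, multiply it by $J$, and blow it up.
\end{proof}

\subsection{Points of codimension at most two, and patching.}

\begin{lem}\label{codimtwo}
Let $\Y'\to\Y$ be a morphism of $H$-models and $\Xi\subset\Y$ a finite invariant set of points of codimension at most two. There is an $H$-model $\Y''\to\Y'$ which is regular above $\Xi$, and whose center lies in $\Sing\Y'$ and above $\overline\Xi$.
\end{lem}

\begin{proof}
Apply Proposition \ref{CJS}(i) to the base change of $\Y'$ to the semilocalization of $\Y$ at $\Xi$. Extend the centers by schematic closure.
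\end{proof}

The next lemma is an equivariant form of an argument of J. Novacoski and M. Spivakovsky \cite{NS}.

\begin{lem}\label{closure}
Let $\Y$ be an $H$-model and $z\in\Reg\Y$ a point of the closed fiber with finite orbit. There is an $H$-model above $\Y$ which is isomorphic to $\Y$ near $z$ and regular along the closure of $z$.
\end{lem}

\begin{proof}
Let $W$ be the reduced closure of the orbit, $I$ its ideal and $c$ the codimension of $z$. Blow up the Fitting ideal $\mathrm{Fitt}_c(I/I^2)$ on $W$, then apply Proposition \ref{CJS}(i). This gives an invariant ideal $\mathfrak a\supseteq I$, trivial at $z$, whose blowing up $W'\to W$ is regular. The sheaf $I/I^2$ is locally free away from $V(\mathfrak a)$, and its pullback to $W'$ is locally free of rank $c$ modulo torsion.

Blow up $\mathfrak a$ on $\Y$. Let $R$ be the local ring at a point of $W'$, let $P$ be the ideal of $W'$, and write $\mathfrak aR=aR$. We can choose generators $f_1,\dots,f_q$ of $IR$ and an integer $e$ such that
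$$a^eP\subseteq IR,\qquad a^ef_l\in IP\quad(l>c).$$
By quasi-compactness, one $e$ works at all points of $W'$. Now blow up the pullback of $I+\mathfrak a^{2e}$. The strict transform of $W'$ lies in the chart $R_1=R[I/a^{2e}]$. Let $P_1=(I/a^{2e})R_1$. Then $P\subseteq a^eP_1$, so $R_1/P_1=R/P$ is regular. For $l>c$ we get $f_l/a^{2e}\in a^{-e}P_1P\subseteq P_1^2$. Thus $P_1$, which has height $c$, is generated by $c$ elements near $W'$. So $R_1$ is regular along $W'$.
\end{proof}

The $H$-models form a directed family $(\Y_i)$, with $\Y_0=\X$. Its projective limit $\mathfrak X$ is a quasi-compact space with an action of $H$, and it surjects onto each $\Y_i$. We denote by $\fU(\Y_i)\subseteq\mathfrak X$ the preimage of $\Reg\Y_i$. It is open and invariant. The following is Zariski's patching argument \cite{Za}, {\it cf.} \cite{CP} section 4.1.

\begin{prop}\label{patch}\textbf{(Patching).}
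For any two $H$-models $\Y_1,\Y_2$, there is an $H$-model $\Y_3$ with $\fU(\Y_3)\supseteq\fU(\Y_1)\cup\fU(\Y_2)$.
\end{prop}

\begin{proof}
Let $U=\Reg\Y_1$. Neither Proposition \ref{princ} nor Lemma \ref{codimtwo} shrinks the sets $\fU$. By the former, we may assume that $\Y_2$ is the blowing up of an invariant open ideal $I$ on $\Y_1$. This ideal is invertible at all but finitely many points of codimension at most two in $U$. By the latter, we may then assume that $\Y_2$ is regular above every $\xi\in U$ of codimension at most two.

Apply Proposition \ref{princ} to $I$. This gives the blowing up $\Y'_1\to\Y_1$ of an ideal $Q$, and $\Y'_1$ dominates $\Y_2$. Apply it again to $Q\cO_{\Y_2}$. This gives $\Y'_2\to\Y_2$, and $\Y'_2$ dominates $\Y'_1$. Above $\Spec\cO_{U,\xi}$, the second sequence only blows up points of regular surfaces at which $Q$ is not invertible. By Proposition \ref{Abh} and induction, $\Y'_1$ dominates each of its steps there. So $\Y'_2\to\Y'_1$ is an isomorphism above $U\setminus\Phi$, for a finite invariant set $\Phi\subset U$ of closed points.

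Write $\Y'_2$ as the blowing up of an invariant open ideal $J$ on $\Y'_1$. Let $J^\flat$ be the divisorial part of $J$ above $U$, and $J$ itself above $\Y_1\setminus\Phi$. These agree on the overlap. The blowing up $\Y_3$ of $J^\flat$ equals $\Y'_1$ above $U$ and $\Y'_2$ above $\Y_1\setminus\Phi$.
\end{proof}

\section{Reduction to local uniformization.}

\subsection{Periodic points.}

\begin{defn}
A point $y=(y_i)\in\mathfrak X$ is periodic if every $y_i$ has a finite $H$-orbit.
\end{defn}

\begin{lem}\label{periodic}
Every nonempty closed invariant subset of $\mathfrak X$ contains a periodic point.
\end{lem}

\begin{proof}
By quasi-compactness and Zorn's Lemma, we may assume that the subset $M$ is minimal. Let $M_i$ be the closure of its image in $\Y_i$. The maps $M_j\to M_i$ are surjective by properness, so $M=\varprojlim M_i$ surjects onto $M_i$. Hence $M_i$ is a minimal nonempty closed invariant subset too.

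The image in $M_i$ of an irreducible component of $M_j$ has finitely many translates. By minimality they cover $M_i$, so they are its irreducible components. The generic points of the $M_i$ thus form a projective system of nonempty finite sets. Any element of its limit is periodic.
\end{proof}

Fix a periodic point $y$ above the closed point of $\Spec A$. Let $H_i$ be the stabilizer of $y_i$; it has finite index in $H$. We put
$$O_i:=\cO_{\Y_i,y_i},\qquad O:=\bigcup_iO_i,\qquad \m O_0=xO_0,$$
and denote by $K$ the quotient field of $O$. The group $H_i$ acts on $O_i$ and on $K$, but not on $O$ in general.

\begin{lem}\label{uniform}
Let $J$ be an open ideal on some $\Y_i$. For $j\gg0$, the ideal $JO_j$ is principal and stable under $H_j$.
\end{lem}

\begin{proof}
For a subgroup $G\subseteq H$ of finite index, let $J_G=\sum_{g\in G}gJ$. Choose a linearized invertible sheaf $L$ such that $JL$ is globally generated. Then $J_GL$ is generated by $\sum_{g\in G}g\Gamma(JL)$. These modules contain $\m^N\Gamma(L)$ for a fixed $N$, so they satisfy the descending chain condition. We may therefore fix $G$ such that $J_{G'}=J_G$ for all $G'\subseteq G$ of finite index.

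The ideal $J_G$ has finitely many translates under $H$. For $j\gg0$, these translates and their pairwise sums are invertible on $\Y_j$. Their extensions to $O_j$ form a finite totally ordered set on which $H_j$ acts, so each of them is stable. Finally, $J_GO_j$ is the sum of the ideals $g(JO_j)$, $g\in G\cap H_j$. Being principal, it equals one of them. Being stable, it equals $JO_j$.
\end{proof}

In particular, $O$ has a center on every model, invariant or not. Choose a valuation $\nu$ of $K$ whose ring dominates $O$, and let
$$v(f):=\sup\{a/b:\ a\ge0,\ b>0,\ b\nu(f)\ge a\nu(x)\}\in[0,\infty],\qquad f\in O.$$
This is a semivaluation, i.e. a valuation which may take the value $\infty$ on nonzero elements. It has $v(x)=1$. Lemma \ref{uniform}, applied to $(f,x^N)$, shows that for given $f$ and $N$ we have
\begin{equation}\label{eqv}
\min\{v(hf),N\}=\min\{v(f),N\}\quad\text{for all }h\in H_j,\ j\gg0 .
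\end{equation}
Let $z_i\in\Y_i$ be the center of $v$, defined by the prime $\{f\in O_i:v(f)>0\}$.

\begin{lem}\label{nonclosed}
If some $z_i$ has codimension at most two, then $y\in\fU(\Y)$ for some $H$-model $\Y$.
\end{lem}

\begin{proof}
Every $z_j$ has a finite orbit, by (\ref{eqv}) applied to generators of its prime. By Lemma \ref{codimtwo}, some $z_j$ is a regular point. Apply Lemma \ref{closure} to it. On the new model, the image of $y$ lies in the closure of $z_j$.
\end{proof}

\subsection{Charts and proof of Theorem \ref{local}.}

We may now assume:

\smallskip
\noindent{\bf (C)} every $z_i$ has codimension three.
\smallskip

Then $z_i=y_i$ is a closed point, the residue field of $O$ is algebraic over $k$, and the maximal ideal of $O$ is $\{v>0\}$. Finitely generated ideals of $O$ which contain a power of $x$ are principal. So an element of finite value divides a power of $x$, and
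\begin{equation}\label{eqdiv}
f,g\in O,\quad v(g)<\infty,\quad v(f)\ge v(g)\ \Longrightarrow\ f\in gO .
\end{equation}
Let $r$ be the dimension of the $\Q$-vector space spanned by the finite values of $v$.

\begin{defn}\textbf{(Charts).}
A chart is a regular local ring $R$, which is the local ring of a model at the center of $O$, such that $x$ is a unit times $x_1^{a_1}\cdots x_e^{a_e}$, with all $a_l>0$ and $(x_1,\dots,x_e)$ part of a regular system of parameters. We call $x_1,\dots,x_e$ its boundary parameters. The chart is sharp if $e=r$ and the $v(x_l)$ are linearly independent over $\Q$.
\end{defn}

By Lemma \ref{regmodels}, every $O_i$ is contained in a chart. An element of finite value is a unit times a boundary monomial in all large enough charts. So $1\le r\le3$, and in such a chart the vector $(v(x_l))$ lies in the relative interior of a regular cone $\sigma\subseteq\mathbb R^e_{\ge0}$ of dimension $r$. Adjoin the monomials in the $x_l$ with exponents in $\sigma^\vee\cap\Z^e$ and localize at the center of $O$. This gives a sharp chart $R^\sigma$. Hence every $O_i$ is contained in a sharp chart.

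\begin{thm}\label{stable}
Under assumption {\bf (C)}, some sharp chart is stable under some $H_j$.
\end{thm}

This is proved in chapters 4 and 5.

\begin{lem}\label{globalize}
Theorem \ref{stable} implies that $y\in\fU(\Y)$ for some $H$-model $\Y$.
\end{lem}

\begin{proof}
Let $R$ be the stable chart. It is a local ring of the blowing up of an open ideal $J$. The group $H_j$ permutes the boundary parameters up to units, and these have distinct values. By (\ref{eqv}), it fixes each of them up to a unit for $j\gg0$. So $JR$ is stable. Replacing $J$ by $\sum_{h\in H_j}hJ$ then changes neither $JR$ nor the local ring of the blowing up. Thus $R$ is a local ring of an $H_j$-model.

Let $\mathfrak p$ be the ideal of the closed point $y_j\in\Y_j$, and choose $M$ with $Mv(\mathfrak p)\ge1$. Apply Proposition \ref{princ} with $G=H_j$, first to the ideal defining $\Y_j$ and then to $\mathfrak p^M+\m$. We get an $H_j$-invariant ideal $J'\supseteq\m^N\cO_{\Y_j}$ whose blowing up has a regular local ring $R'$ at the center of $O$, with $\mathfrak p^MR'\subseteq xR'$.

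Let $J''=J'+\mathfrak p^{MN}$. Then $J''R'=J'R'$, so $R'$ is also a local ring of the blowing up of $J''$. The ideals $hJ''$, $h\in H/H_j$, are supported at distinct closed points. The blowing up of their product is the required $H$-model.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Lemmas \ref{periodic}, \ref{nonclosed} and \ref{globalize}, the sets $\fU(\Y_i)$ cover $\mathfrak X$. By quasi-compactness and Proposition \ref{patch}, there is a regular $H$-model.

It remains to achieve normal crossings. At each stage, $E$ denotes the reduced closed fiber and $D_l$ the closure of the part of $D_l$ away from $E$. Apply Proposition \ref{CJS}(ii) to $E$ with empty boundary, then to $D_1$ with boundary $E$. Now $D_1$ is regular and $D_1+E$ is s.n.c.

Blow up repeatedly the points of $D_1$ where the support of $(E+D_2)|_{D_1}$ is not s.n.c., until there are none. Then blow up the singular points of $E\cap D_1$ once. The components of $E\cap D_1$ now form two invariant families, old and new, each with pairwise disjoint members. Blowing up those members of one family which lie on $D_2$ leaves $D_1$ unchanged and lowers their coefficients in $D_2|_{D_1}$. After finitely many such steps, $D_2|_{D_1}$ has no component in $E$. Then $D_1+D_2+E$ is s.n.c. near $D_1$.

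Finally, apply Proposition \ref{CJS}(ii) to $D_2$ with boundary $E$. Its centers lie in $D_2\cap E$. Near a point of $D_1$, such a center is this point or the curve $D_2\cap E$. So it is a stratum, and the s.n.c. property near $D_1$ persists. All centers used are invariant and lie in the closed fiber.
\end{proof}

\section{Rational rank two or three.}

In this chapter we prove Theorem \ref{stable} for $r\ge2$.

Let $R$ be a sharp chart and give positive rational weights $\alpha$ to its boundary parameters. Adjoin to $R$ all Laurent monomials of nonnegative weight in them. Localize at the prime generated by the maximal ideal of $R$ and the monomials of positive weight. We call the result $Q_\alpha(R)$.

Choose a basis $\xi,\tau_2,\dots,\tau_r$ of the group of monomials, with $\xi$ of positive weight and the $\tau_l$ of weight zero. Then $Q_\alpha(R)/(\xi)$ is a localization of $(R/(x_1,\dots,x_r))[\tau^{\pm1}]$ of dimension $3-r$. So $Q_\alpha(R)$ is regular of dimension $4-r\le2$. The only prime factor of $x$ in it is $\xi$, which defines the monomial valuation $\nu_\alpha$.

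Choose sharp charts $R_0,R_1,R_2$ and indices $i\le j$ with
$$R_0\subseteq O_i\subseteq R_1\subseteq O_j\subseteq R_2 .$$
By Lemma \ref{uniform}, we may assume that $H_j$ multiplies each boundary parameter of $R_1$ by units of $O_j$. For $h\in H_j$ we have $R_0\subseteq hR_1\subseteq R_2$.

Let $\alpha$ be positive rational weights for $R_2$. The boundary parameters of $R_0$ and of $hR_1$ are units times monomials in those of $R_2$, with exponent matrices of nonzero determinant. So $\alpha$ induces weights for these rings, and we get local inclusions
$$Q_\alpha(R_0)\subseteq Q_\alpha(hR_1)=hQ_\alpha(R_1)\subseteq Q_\alpha(R_2).$$
If $r=3$, these are discrete valuation rings, so they are equal. If $r=2$, the rings $hQ_\alpha(R_1)$ form a finite totally ordered set by Proposition \ref{Abh}. In both cases $H_j$ stabilizes $Q_\alpha(R_1)$. Hence it fixes the monomial valuation $\nu_\alpha$ of $R_1$.

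The weights for $R_1$ so obtained are the rational points of an open cone. This cone contains the vector of values of the boundary parameters of $R_1$. Choose a regular cone $\sigma$, with generators $\alpha_1,\dots,\alpha_r$ in this open cone, which contains this vector in its interior. Put $R=R_1^\sigma$ and
$$C:=\{f\in O_i[1/x]:\ \nu_{\alpha_l}(f)\ge0,\ 1\le l\le r\}.$$
The ring $C$ is $H_j$-stable. It is contained in $R$, because $R$ is normal and the $\nu_{\alpha_l}$ are its boundary valuations.

We claim that $R$ is a localization of $C$. Write $R$ as a localization of $O_i[J/f]$, with $J$ open, $f\in J$ and $JR=fR$. Then $f$ is a unit times a boundary monomial of $R$. So some power $f^n$ is a unit of $R$ times a Laurent monomial $g$ in the boundary parameters of $R_0$. Since $g$ is a unit of $O_i[1/x]$, we have $J^n/g\subseteq C$. The claim follows from $J/f=(Jf^{n-1}/g)\cdot(f^n/g)^{-1}$.

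Take $j'\ge j$ with $R\subseteq O_{j'}$. The group $H_{j'}$ stabilizes $C$ and the maximal ideal of $O_{j'}$. So it stabilizes $R$.

\section{Rational rank one.}

In this chapter we prove Theorem \ref{stable} for $r=1$. Thus $v$ takes its values in $\Q\cup\{\infty\}$.

\subsection{A regular fiber.}

The use of $H^1$ to control one-dimensional fibers of birational morphisms is classical, see e.g. \cite{Da}. We need the following local statement.

\begin{prop}\label{fiber}
Let $(R,\m_R,\kappa)$ be an excellent regular local ring of dimension three. Let $R'$ be a regular local ring of dimension three which dominates $R$ and is essentially of finite type over it. Assume that $s\in R$ is a regular parameter of both rings, that $R'[1/s]$ is a localization of $R$, and that $\dim R'/\m_RR'=1$. Then $R'/\sqrt{\m_RR'}$ is regular.
\end{prop}

\begin{proof}
Choose $c\in\m_{R'}$ such that $(\m_R,c)R'$ is $\m_{R'}$-primary. The units of $R'[1/s]$ are units of $R'$ times powers of $s$. After multiplying $c$ by a unit, we thus have $c=a/s^n$ with $a\in\m_R\setminus sR$ and $n\ge1$.

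Let $Y$ be the normalized blowing up of $(a,s^n)$. The function $c$ defines a finite morphism $Y\to\PP^1_R$. By Zariski's Main Theorem, $R'$ is the local ring of $Y$ at a point where $c\ne\infty$. Let $F$ be the reduced closed fiber of $Y$. It is connected, and each of its components maps onto $\PP^1_\kappa$.

By Proposition \ref{CP}(ii), $Y$ is dominated by an iterated blowing up $Y'$ of $\Spec R$ along regular centers. Since $Y$ is normal, $H^1(Y,\cO_Y)$ injects into $H^1(Y',\cO_{Y'})=0$. The fibers of $Y$ have dimension at most one, so $H^2$ vanishes on coherent sheaves. Therefore $H^1(F,\cO_F)=0$.

The Cartier divisor $\{c=\infty\}$ is finite over $V(s)$, and each of its components dominates $V(s)$. The morphism $Y\to\Spec R$ is an isomorphism at the generic point of $V(s)$, and $V(s)$ is normal. So this divisor, with its reduced structure, is isomorphic to $V(s)$. It therefore meets $F$ in a single point $P$, which is $\kappa$-rational. Every component of $F$ passes through $P$.

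Let $\tilde F\to F$ be the normalization away from $P$ and the identity near $P$. The curve $\tilde F$ is reduced, connected and has a rational point, so $H^0(\cO_{\tilde F})=\kappa$. Since $H^1(\cO_F)=0$, the finitely supported sheaf $\cO_{\tilde F}/\cO_F$ has no nonzero section. So $F\setminus\{P\}$ is regular.
\end{proof}

\subsection{Cells and elementary moves.}

Let $B=O_0[1/x]$. Let $\cW$ be the set of semivaluations $u:B\to\Q\cup\{\infty\}$ with $u\ge0$ on $O_0$ and $u\le v$ on $B$. It is ordered pointwise. Every $u\in\cW$ has $u(x)=1$. We put
$$S_u:=\{f\in B:\ u(f)=v(f)<\infty\},\qquad B_u:=S_u^{-1}B .$$
If $w\le u$ in $\cW$, then $B_w\subseteq B_u$, and $w\le u\le v$ holds on $B_w$.

Suppose that $w\in\cW$ is a valuation of $K$ with values in $\frac1N\Z$. Let $s$ be an indeterminate and
$$\cR(w):=\bigoplus_{n\in\Z}\{f\in B_w:\ w(f)\ge n/N\}\,s^{-n},\qquad G(w):=\cR(w)/(s).$$
Thus $G(w)$ is the graded ring of $B_w$. We grade it by the values of $w$ and write $\ini_wf$ for initial forms. An element $fs^{-n}\in\cR(w)$ is a unit exactly when $v(f)=n/N$. The other homogeneous elements span a prime ideal $\mathfrak M$, with image $\mathfrak n\subset G(w)$. By (\ref{eqdiv}) and {\bf (C)}, $\cR(w)/\mathfrak M$ is integral over $k[(xs^{-N})^{\pm1}]$.

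\begin{defn}\textbf{(Cells).}
Such a valuation $w$ is a cell if $G(w)$ is regular, and $\cR(w)$ is obtained from a finitely generated graded $O_0$-subalgebra by inverting homogeneous elements. A parameter of $w$ is an element $z\in B_w$ with $\ini_wz\in\mathfrak n\setminus\mathfrak n^2$.
\end{defn}

The definition does not depend on $N$: replacing $N$ by a multiple adjoins a root of $s$. For a cell, $\cR(w)_{\mathfrak M}$ is a regular local ring with regular parameter $s$. It has dimension three by the dimension formula. So $\mathfrak n$ is generated by two homogeneous elements. For $h\in H_0$ we write $hw:=w\circ h^{-1}$.

\begin{lem}\label{finite}
Let $w$ be a cell.
\begin{itemize}
\item[(i)] There are finitely many $f_l\in O_0$ and $q_l\in\Q$ such that, for $u\in\cW$, we have $u\ge w$ if and only if $u(f_l)\ge q_l$ for all $l$.
\item[(ii)] For $j\gg0$ and all $h\in H_j$, $hw$ is a cell and $h$ maps $\cR(w)$ onto $\cR(hw)$. Statement (i) then holds for $hw$ with the pairs $(hf_l,q_l)$.
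\end{itemize}
\end{lem}

\begin{proof}
Let $\mathcal A$ be a subalgebra as in the definition. We may take it generated by $s$, $(xs^{-N})^{\pm1}$ and elements $f_ls^{-Nq_l}$ with $f_l\in O_0$. We include generators of $\mathcal A\cap\mathfrak M$ among the latter. Every homogeneous element of $\cR(w)$ is a quotient of two homogeneous elements of $\mathcal A$, with denominator $bs^{-n}$ satisfying $v(b)=n/N$.

If $u(f_l)\ge q_l$ for all $l$, then $u(a)\ge n/N$ for every $as^{-n}\in\mathcal A$. Equality holds for denominators because $u\le v$. This proves (i).

By (\ref{eqv}), for $j\gg0$ and $h\in H_j$, the semivaluation $v'=v\circ h$ has $v'(f_l)\ge q_l$, with strict inequality when $v(f_l)>q_l$. The elements $as^{-n}\in\mathcal A$ with $v'(a)>n/N$ then span a proper ideal containing $\mathcal A\cap\mathfrak M$. But $\mathcal A\cap\mathfrak M$ is maximal among proper homogeneous ideals, by the integrality noted above. So the two ideals are equal. It follows that $v'\ge w$ on $B$, with equality exactly on $S_w\cup\{0\}$. This means that $hw\in\cW$ and $S_{hw}=hS_w$, which gives (ii).
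\end{proof}

The following construction is MacLane's augmentation \cite{ML}, written in terms of extended Rees algebras as in \cite{Wl}. Let $z$ be a parameter of a cell $w$, and let $b\in\Q$ satisfy $w(z)<b\le v(z)$. Choose $N$ with $Nb\in\Z$ and put $T=zs^{-Nb}$. Since $s$ and $zs^{-Nw(z)}$ form a regular sequence, we have
\begin{equation}\label{eqmove}
\cR(w)[T]/(s)=\bigl(G(w)/(\ini_wz)\bigr)[T],
\end{equation}
a polynomial ring over a regular domain. The $s$-adic order, divided by $N$, therefore defines a valuation $w'$ of $K$, and $\cR(w)[T]$ is its Rees algebra on $B_w$. Since $b\le v(z)$, we have $w'\le v$. So $w'$ is a cell, and $G(w')$ is a homogeneous localization of (\ref{eqmove}). For $u\in\cW$,
\begin{equation}\label{equniv}
u\ge w'\iff u\ge w\ \text{ and }\ u(z)\ge b .
\end{equation}

\begin{defn}\textbf{(Moves).}
We write $w'=[w;z,b]$ and say that $w'$ is obtained from $w$ by a move. We also allow $[w;z,w(z)]:=w$.
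\end{defn}

\begin{lem}\label{cofinal}
There is a cell $w_0$ with the following property. Given finitely many $f_l\in O_0$ and $q_l\in\Q$ with $v(f_l)\ge q_l$, finitely many moves lead from $w_0$ to a cell $w$ with $w(f_l)\ge q_l$ for all $l$.
\end{lem}

\begin{proof}
Consider pairs $(R,g)$ of the following kind. The ring $R$ is regular local, essentially of finite type over $O_0$, and dominated by $O$. The element $g=x_1\cdots x_e$ is a product of part of a regular system of parameters, $v(g)<\infty$, and $R[1/g]$ is a localization of $B$.

Let $w_R$ be the monomial valuation with $w_R(x_l)=v(x_l)$. Its Rees algebra on $R[1/g]$ is $R[s,X_1^{\pm1},\dots,X_e^{\pm1}]$, where $X_l=x_ls^{-Nv(x_l)}$. Modulo $s$, this is a Laurent polynomial ring over $R/(x_1,\dots,x_e)$. So $w_R$ is a cell, and for $u\in\cW$,
\begin{equation}\label{eqpair}
u\ge w_R\iff R[1/g]\subseteq B_u\ \text{ and }\ u\ge0\text{ on }R .
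\end{equation}
Any chart gives such a pair. We let $w_0$ be the cell of one of them.

Let $I\subset R$ define a regular center having normal crossings with $\mathrm{div}(g)$, with $b:=v(I)<\infty$. It is generated by some of the $x_l$ and by further regular parameters $z_1,\dots,z_n$. Let $f$ be one of these generators with $v(f)=b$. Let $R'\subseteq O$ be the localization of $R[I/f]$, and $g'$ a reduced equation of $\mathrm{div}(fg)$. Then $(R',g')$ is again a pair.

Let $w'$ be obtained from $w_R$ by raising $z_1,\dots,z_n$ in turn to the value $b$. These are moves by (\ref{eqmove}). By (\ref{equniv}) and (\ref{eqpair}), $w_{R'}\ge w'$. Conversely, $f$ is a unit of $B_{w'}$ and $w'(I)=w'(f)$. So $R'[1/g']\subseteq B_{w'}$ and $w'\ge0$ on $R'$. Hence $w'=w_{R'}$.

If $v(f_l)=\infty$, we replace $f_l$ by $f_l+x^n$ with $n\ge q_l$. This does not change the condition $w(f_l)\ge q_l$. So we may assume that $F=\prod f_l$ has finite value. Apply Proposition \ref{CJS}(ii), with boundary $\mathrm{div}(g)$, to the remaining components of $\mathrm{div}(F)$. Then take their strict transform as a last center. All centers lie in $\mathrm{div}(F)$, so they have finite value. We reach a pair $(R',g')$ in which $F$ is a unit of $R'[1/g']$. Then $w_{R'}(f_l)=v(f_l)$.
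\end{proof}

\subsection{Least upper bounds.}

\begin{lem}\label{power}
Let $w\le W$ be cells and $f$ a parameter of $w$ with $W(f)<v(f)$. Then $\ini_Wf$ is a unit times $(\ini_Wz)^n$, for some parameter $z$ of $W$ and some $n\ge1$.
\end{lem}

\begin{proof}
Replace $w$ by $[w;f,W(f)]$. We still have $w\le W$ by (\ref{equniv}), and $f$ is still a parameter by (\ref{eqmove}). So we may assume $w(f)=W(f)$.

Choose a common $N$. Let $R\subseteq R'$ be the localizations of $\cR(w)\subseteq\cR(W)$ at their primes $\mathfrak M$. The rings $R[1/s]\subseteq R'[1/s]$ are both localizations of $B[s^{\pm1}]$. The element $\phi=fs^{-Nw(f)}$ lies in $\m_R$, but not in the prime $\mathfrak p=sR'\cap R$.

If $\mathfrak p=sR$, then $w=W$ and we take $z=f$. Otherwise $\mathfrak p$ has height two, and $(\mathfrak p,\phi)$ is $\m_R$-primary. Then $\sqrt{\m_RR'}=\sqrt{(s,\phi)R'}$ has height two. By Proposition \ref{fiber}, the quotient by this ideal is regular. So the homogeneous ideal $\sqrt{(\ini_Wf)}$ is generated by the initial form of a parameter.
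\end{proof}

\begin{thm}\label{join}
Let $w\le W$ be cells, and let $w'$ be obtained from $w$ by finitely many moves. Then $\{W,w'\}$ has a least upper bound in $\cW$, and it is a cell.
\end{thm}

\begin{proof}
By induction we may assume $w'=[w;f,b]$. We look for the least element of
$$\mathcal U:=\{u\in\cW:\ u\ge W,\ u(f)\ge b\}.$$
Note that $v\in\mathcal U$. If $W(f)\ge b$, the least element is $W$. Otherwise we argue by induction on the integer $n$ of Lemma \ref{power}.

\smallskip
\noindent{\it Step 1: an expansion.} Let $z$ be as in that lemma and $D=G(W)/(\ini_Wz)$, a regular domain. We can write
\begin{equation}\label{eqexp}
f=a_nz^n+a_{n-1}z^{n-1}+\dots+a_0,\qquad a_i\in B_W,
\end{equation}
where $a_n$ is a unit, and where for each $i<n$ we have $W(a_iz^i)>W(f)$ and
\begin{equation}\label{eqalt}
W(a_iz^i)\ge b\quad\text{or}\quad\text{the class $\bar a_i\in D$ of $\ini_Wa_i$ is nonzero}.
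\end{equation}
Indeed, start from $f=a_nz^n+a_0$ and treat $i=0,1,\dots$ in turn. If (\ref{eqalt}) fails, write $a_i=a'z+a''$ with $W(a'')>W(a_i)$, replace $a_i$ by $a''$, and add $a'$ to $a_{i+1}$. This stops because $W$ is discrete. Put
$$\lambda:=\min\Bigl\{\frac{b-W(f)}n,\ \min_{i<n}\frac{W(a_iz^i)-W(f)}{n-i}\Bigr\}>0 .$$
Only finitely many values of $\lambda$ are possible. We choose $z$ and (\ref{eqexp}) so that $\lambda$ is maximal.

\smallskip
\noindent{\it Step 2: a forced move.} Let $u\in\mathcal U$ and $\mu=u(z)-W(z)$. Suppose that $\mu<\lambda$. For $i<n$ we get
$$u(a_iz^i)\ge W(f)+(n-i)\lambda+i\mu>W(f)+n\mu=u(a_nz^n).$$
So $u(f)=W(f)+n\mu<b$, a contradiction. Hence $u(z)\ge W(z)+\lambda$ for all $u\in\mathcal U$, and in particular for $u=v$. The cell $W'=[W;z,W(z)+\lambda]$ is therefore defined, and it is a lower bound of $\mathcal U$. We have $W'(f)\ge W(f)+n\lambda$. If $W(f)+n\lambda=b$, then $W'\in\mathcal U$ and we are done.

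\smallskip
\noindent{\it Step 3: the exponent drops.} Assume $W(f)+n\lambda<b$. By (\ref{eqmove}) and (\ref{eqalt}),
$$\ini_{W'}f=P(T):=\bar a_nT^n+\sum_i\bar a_iT^i\in D[T].$$
The sum runs over the nonempty set of indices $i<n$ which achieve $\lambda$. Lemma \ref{power} applies to $w\le W'$ and gives an exponent $n'$. Since $\bar a_n$ is a unit, $n'$ is the multiplicity of an irreducible factor of $P$ over the quotient field of $D$. So $n'\le n$.

Suppose $n'=n$. Then $P=\bar a_n(T-d)^n$. We have $d\in D$ because $D$ is normal, and $d$ is homogeneous of degree $W(z)+\lambda$. Lift $d$ to $e\in B_W$ of this value, and put $z'=z-e$. Then $z'$ has the same $W$-initial form as $z$. It defines the same cell $W'$, with new variable $T'=T-d$, and $\ini_{W'}f=\bar a_nT'^n$.

Take an expansion (\ref{eqexp}) with respect to $z'$. If some $i<n$ had $W(a'_iz'^i)\le W(f)+(n-i)\lambda$, then by (\ref{eqalt}) the form $\ini_{W'}f$ would contain a term of degree less than $n$ in $T'$. So this expansion has a larger $\lambda$, which is a contradiction.

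Thus $n'<n$. Replacing $W$ by $W'$ does not change $\mathcal U$, and the induction applies.
\end{proof}

\subsection{Invariant cells and proof of Theorem \ref{stable}.}

We call a cell $w$ {\it invariant} if $hw=w$ for all $h$ in some $H_j$.

\begin{prop}\label{invcell}
There exists an invariant cell.
\end{prop}

\begin{proof}
Let $w_0$ be as in Lemma \ref{cofinal}, and let $H_j$ be given by Lemma \ref{finite}(ii) for $w_0$. The condition ``$u\ge hw_0$ for all $h\in H_j$'' reads $u(hf_l)\ge q_l$ for all $h$ and $l$. Since $O_0$ is Noetherian, the orbit of $f_l$ generates the same ideal as a finite part of it. So finitely many of these inequalities imply the others. They hold for $v$. By Lemma \ref{cofinal}, a chain of moves leads from $w_0$ to a cell $w_1$ with
$$w_1\ge hw_0\quad\text{for all }h\in H_j .$$

Choose $j'\ge j$ such that Lemma \ref{finite}(ii) holds for all cells of this chain. For $h\in H_{j'}$, the cell $hw_1$ is obtained from $hw_0$ by moves. By Theorem \ref{join}, for any cell $W\ge w_1$, the least upper bound of $W$ and $hw_1$ exists and is a cell. Hence $w_1$ and finitely many of its translates under $H_{j'}$ have a least upper bound, which is a cell. By Noetherianity again, a suitable finite set of translates has the same upper bounds as the whole orbit. So the orbit has a least upper bound $W$, and $W$ is a cell.

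For $j''\gg j'$ and $h\in H_{j''}$, the cell $hW$ is also an upper bound of this orbit. So $hW\ge W$. The same holds for $h^{-1}$, whence $hW=W$.
\end{proof}

The part of degree zero of $\cR(w)$ may have a cyclic quotient singularity. It remains to remove it. For a cell $w$, let $\Lambda(w)=w(B_w^\times)$, a discrete subgroup of $\Q$ containing $1$.

\begin{lem}\label{round}
There exists an invariant cell $w$ whose value group is $\Lambda(w)$.
\end{lem}

\begin{proof}
Let $w$ be an invariant cell and $\Lambda=\Lambda(w)$. Choose parameters $z_1,z_2$ whose initial forms generate $\mathfrak n$. Let $L=\{l:w(z_l)\notin\Lambda\}$. All nonzero homogeneous elements of $D:=G(w)/(\ini_wz_l:l\in L)$ have their degree in $\Lambda$. So we are done if $L=\emptyset$. We argue by induction on $|L|$.

Denote by $\lceil a\rceil$ the least element of $\Lambda$ which is $\ge a$. For $l\in L$ put $t_l=\lceil w(z_l)\rceil-w(z_l)>0$. Let $\theta\in(0,1]$ be the largest number such that $w(z_l)+\theta t_l\le v(z_l)$ for all $l\in L$. It is rational. Let $w'$ be obtained by raising each $z_l$, $l\in L$, to the value $w(z_l)+\theta t_l$. We claim that $w'$ is the least $u\in\cW$ such that
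\begin{equation}\label{eqround}
u(f)\ge(1-\theta)w(f)+\theta\lceil w(f)\rceil\quad\text{for all }f\in B\setminus\{0\}.
\end{equation}

Any such $u$ satisfies $u\ge w$, and (\ref{eqround}) extends to $B_w$. So $u\ge w'$ by (\ref{equniv}). Conversely, let $F^a=\{f\in B_w:w(f)\ge a\}$. The property of $D$ gives $F^a\subseteq F^{\lceil a\rceil}+\sum_{l\in L}z_lF^{a-w(z_l)}$. Iterating, with multi-indices $i$ supported on $L$, we get
$$F^a\subseteq\sum_{|i|<M}z^iF^{\lceil a-w(z^i)\rceil}+\sum_{|i|=M}z^iF^{a-w(z^i)} .$$
On the second sum, $w'\ge\lceil a\rceil$ for $M\gg0$. On a term of the first sum, $w'\ge(1-\theta)c+\theta(c+i\cdot t)$, where $c=w(z^i)+\lceil a-w(z^i)\rceil\ge a$. Since $c+i\cdot t\in\Lambda$, this is at least $(1-\theta)a+\theta\lceil a\rceil$. The claim is proved.

For $j\gg0$ and $h\in H_j$, the cell $hw'$ also satisfies (\ref{eqround}). So $hw'\ge w'$, and $w'$ is invariant.

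The ring $G(w')$ is a homogeneous localization of $D[T_l:l\in L]$, and $\Lambda(w')\supseteq\Lambda$. If $\theta=1$, all its degrees lie in $\Lambda$. If $\theta<1$, some $T_l$ is a unit, so its degree lies in $\Lambda(w')$. If all $T_l$ are units, we are done. Otherwise $|L|=2$, and the other variable is the initial form of a parameter, modulo which all degrees lie in $\Lambda(w')$. So the set $L$ for $w'$ has at most one element.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable} for $r=1$]
Let $w$ be as in Lemma \ref{round}, with value group $\frac1N\Z$. Choose a unit $\xi$ of $B_w$ with $w(\xi)=1/N$. Put $R=\{f\in B_w:w(f)\ge0\}$. This is a local ring, dominated by $O$ by (\ref{eqdiv}). It is stable under $H_j$ for $j\gg0$ by Lemma \ref{finite}(ii). We have
$$\cR(w)=R[(\xi/s)^{\pm1}],\qquad G(w)=(R/\xi R)[(\xi/s)^{\pm1}].$$
So $R$ is regular, $\xi$ is a regular parameter, and $x$ is a unit times $\xi^N$. Finally, $R$ is a localization of the part of degree zero of the algebra $\mathcal A$ in Lemma \ref{finite}. That part has the form $O_0[f_1/x^n,\dots,f_q/x^n]$, so $R$ is a local ring of a model. Thus $R$ is a sharp chart.
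\end{proof}

\section{Functoriality.}

We now consider pairs $(\X,Z)$ as in Theorem \ref{codimthree}. A morphism of pairs is a regular morphism under which the closed subsets correspond by inverse image. A modification of $\X$ is {\it good} at a point if it is regular there and the reduced preimage of $Z$ is a normal crossings divisor there, not necessarily strict. The good locus is open and commutes with regular base change.

Fix $d\in\{1,2,3\}$. Assume given a sequence of blowing ups $F(\X)\to\X$ with centers above $Z$. Assume that it commutes with morphisms of pairs and is good above all points of codimension less than $d$.

Let $\mathcal C$ be the following category. Its objects are the pairs $(\Spec A,Z)$, with $A$ complete local of dimension $d$, such that $F(A):=F(\Spec A)$ is not everywhere good. Its arrows are the local homomorphisms $A\to A'$ which are morphisms of pairs. By Andr\'e's theorem \cite{An}, a local homomorphism between such rings is regular if and only if it is flat, $\m A'=\m'$, and the residue extension is separable.

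A {\it solution} on $A$ is an open ideal on $F(A)$ whose blowing up is good. Being a solution is preserved and reflected by pullback along arrows. We assume:

\smallskip
\noindent{\bf (I)} every object of $\mathcal C$ has a solution invariant under all its automorphisms.

\subsection{From invariance to compatibility.}

Let $A\to A'$ and $A\to A''$ be arrows. The ring $k'\otimes_kk''$ is reduced. Localize $A'\otimes_AA''$ at a minimal prime $P$ of $k'\otimes_kk''$ and complete. We obtain an object $(A'\otimes_AA'')^\wedge_P$ with arrows from $A'$ and $A''$ which agree on $A$. Indeed, this ring is complete with maximal ideal generated by $\m$, hence Noetherian, and flatness can be checked modulo the powers of $\m$. For the same reasons, the completed colimit of a well ordered chain is an object. So any set of arrows with a common source can be completed to a commutative diagram with a common target. We call this amalgamation.

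\begin{lem}\label{inj}
Let $\Lambda$ be an Artinian local ring, $M$ a $\Lambda$-module, and $D$ a flat $\Lambda$-algebra with reduced fiber. Then $M\otimes_\Lambda D$ injects into $\prod_PM\otimes_\Lambda D_P$, where $P$ runs over the minimal primes of $D$.
\end{lem}

\begin{proof}
Filter $M$ by the powers of the maximal ideal. This reduces the statement to the case of a vector space over the residue field, where it is clear.
\end{proof}

\begin{lem}\label{descent}
Let $A\to C$ be an arrow and $J$ an open ideal on $F(C)$. Assume that the two pullbacks of $J$ to $(C\otimes_AC)^\wedge_P$ agree for every $P$. Then $J$ is the pullback of a unique open ideal on $F(A)$.
\end{lem}

\begin{proof}
Work modulo a power $\m^N$ contained in $J$. By Lemma \ref{inj}, each pullback of $J$ to $(C\otimes_AC)/\m^N$ is determined by its localizations at the primes $P$. So the two pullbacks agree, and faithfully flat descent applies.
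\end{proof}

\begin{prop}\label{compatible}
One can choose a solution $J(A)$ on every object of $\mathcal C$, compatibly with all arrows.
\end{prop}

\begin{proof}
Call a solution on $A$ {\it universal} if its pullbacks under any two arrows $A\to A'$ agree.

\smallskip
\noindent{\it Step 1: every object $A$ has a universal solution.} Suppose not. For each solution $J$ on $A$, choose arrows $\varphi_J,\psi_J:A\to A_J$ giving different pullbacks. Amalgamate the $\varphi_J$ into an arrow $A\to C_0$. By amalgamation again, construct arrows $\iota:C_n\to C_{n+1}$ such that:
\begin{itemize}
\item[(a)] $\iota$ factors through the first arrow $C_n\to(C_n\otimes_AC_n)^\wedge_P$, for every $P$;
\item[(b)] for any two arrows $\alpha,\beta:E\to C_n$, there is $\gamma:C_n\to C_{n+1}$ with $\gamma\alpha=\iota\beta$.
\end{itemize}
Arrows are injective, so (b) involves only a set of data up to isomorphism. Let $C$ be the completed colimit.

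Any two arrows $\alpha,\beta:E\to C_n$ are conjugate under an automorphism of $C$. This is the usual back and forth argument. By (b), choose $\gamma_n$ with $\gamma_n\alpha=\iota\beta$, then $\gamma_{m+1}:C_{m+1}\to C_{m+2}$ with $\gamma_{m+1}\gamma_m=\iota^2$ for $m\ge n$. Then $\gamma_{m+2}\iota^2=\iota^2\gamma_m$. So the families $(\gamma_{n+2i})$ and $(\gamma_{n+2i+1})$ define mutually inverse automorphisms.

Let $\tilde J$ be an invariant solution on $C$. Being open and coherent, it comes from a solution $J_n$ on some $C_n$. By conjugacy, the pullback of $J_n$ under any arrow $C_n\to C_{n+1}$ becomes $\tilde J$ on $C$. By (a), faithful flatness and Lemma \ref{descent}, $J_n$ comes from a solution $J$ on $A$. By conjugacy again, the pullbacks of $J$ under $\varphi_J$ and $\psi_J$ both become $\tilde J$ on $C$. So they are equal, a contradiction.

\smallskip
\noindent{\it Step 2.} In each connected component of $\mathcal C$, choose an object $A$ and a universal solution $J$ on it. (For this choice one works in a fixed universe, or with global choice.) Let $A'$ lie in the same component. By amalgamation there are arrows $A\to C\leftarrow A'$. The pullback of $J$ to $C$ is universal, so it descends to a solution $J(A')$ by Lemma \ref{descent}.

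Two choices of $C$ can be amalgamated over $A'$. The two resulting arrows from $A$ give the same pullback of $J$. So $J(A')$ does not depend on the choice. For an arrow $A'\to A''$, a choice of $C$ for $A''$ is also one for $A'$. This gives compatibility.
\end{proof}

\begin{prop}\label{step}
There is a closed subscheme $V(\X)\subset F(\X)$ above $Z$, commuting with morphisms of pairs, whose blowing up is good above all points of codimension at most $d$.
\end{prop}

\begin{proof}
Let $T\subseteq Z$ be the image of the locus where $F(\X)$ is not good. It is closed, and all its points have codimension at least $d$. Those of codimension $d$ are generic points of $T$, so they form a finite set $\Xi$. For $\xi\in\Xi$, the open ideal $J(\hat\cO_{\X,\xi})$ defines a closed subscheme $V_\xi$ of $F(\X)\times_\X\Spec(\cO_{\X,\xi}/\m_\xi^N)$, $N\gg0$. Let $V(\X)$ be the schematic image of $\coprod V_\xi\to F(\X)$. Its localization at $\xi$ is $V_\xi$. It is empty above all other points of codimension at most $d$. So its blowing up is good as required.

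Let $\Y\to\X$ be a morphism of pairs. The set $\Xi$ for $\Y$ consists of the generic points $\eta$ of the fibers above the points $\xi\in\Xi$. Each $\hat\cO_{\X,\xi}\to\hat\cO_{\Y,\eta}$ is an arrow of $\mathcal C$, so $V_\eta$ is the pullback of $V_\xi$. By Lemma \ref{inj}, $V_\xi\times_\X\Y$ is the schematic closure of these $V_\eta$. Schematic images commute with flat base change. Hence $V(\Y)=V(\X)\times_\X\Y$.
\end{proof}

\subsection{Proof of the theorems and corollaries.}

\begin{proof}[Proof of Theorems \ref{codimthree} and \ref{main}]
Reduced structures, singular loci and strict transforms commute with regular morphisms. At each stage, let $D$ be the reduced preimage of $Z$. We perform the following steps.
\begin{itemize}
\item[(1)] Blow up $Z$, with its reduced structure.
\item[(2)] Apply Proposition \ref{step} with $d=1$. Assumption {\bf (I)} is Theorem \ref{local} with $D_1=D_2=\emptyset$.
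\item[(3)] Apply it with $d=2$. Assumption {\bf (I)} is Theorem \ref{local} with $D_1=D$ and $D_2=\emptyset$.
\item[(4)] Blow up $\Sing D$. Let $D_1$ be the strict transform of $D$ and $D_2$ the reduced exceptional divisor. Above the points of codimension at most two, these are regular divisors meeting transversally in a regular scheme.
\item[(5)] Apply Proposition \ref{step} with $d=3$. Assumption {\bf (I)} is Theorem \ref{local} with these $D_1,D_2$.
\item[(6)] Blow up $\Sing(\Sing D)$, then the strict transform of $\Sing D$.
\end{itemize}
Above the points of codimension at most three, step (6) blows up the triple points and then the double curves of a normal crossings divisor. This makes it strict, and Theorem \ref{codimthree} is proved. The composition is the blowing up of an ideal with zero locus $Z$, by the formula recalled in section 2.1. This proves Theorem \ref{main}.
\end{proof}

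\noindent{\it Proof of Corollary \ref{corlocal}:} every automorphism preserves all the centers. So it preserves the ideal given by that formula.

\smallskip
\noindent{\it Proof of Corollary \ref{cormodel}:} let $\Y$ be a flat projective model of $\Sigma$. Embed $\Sigma$ in the product over $\cO$ of copies of $\Y$ indexed by $G$, using the action. Its closure $\X$ is a reduced projective model on which $G$ acts. Apply Theorem \ref{main} with $Z=\Sing\X$. The generic fiber is unchanged. Every component of $\X'$ dominates $\Spec\cO$, so $\X'$ is flat.

\smallskip
\noindent{\it Proof of Corollary \ref{corstack}:} cover $U\times_\X U$ by a scheme $U_1$ which is \'etale and of finite type over it. Both projections $U_1\to U$ are smooth. By Theorem \ref{codimthree}, the centers attached to $U$ have equal pullbacks to $U_1$, so they descend to $\X$. Regularity and normal crossings can be tested above any point of $U$ lifting a given point of $\X$, and we choose one of codimension at most three. After step (6), the divisor is a union of three regular divisors defined on the stack, so it is strict.

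\end{document}
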